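\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Not}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\rad}{\mathrm{rad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\proofbeg}{\noindent{\bf Proof:\ }}
\newcommand{\pend}{\hfill$\blacksquare$\medskip}

\begin{document}
\title[Primitive Idempotents and exceptional Primes]{Exact Formulas for
primitive Idempotents and the exceptional Primes of Iwahori-Hecke Algebras}
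\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The first part of this paper gives a closed formula for orthogonal primitive
idempotents and matrix units in a Frobenius algebra over any field. It
sharpens a formula of Neunh\"offer and Scherotzke, and its denominators decide
exactly whether a decomposition map is trivial.

The second part studies the primes at which this fails for Iwahori-Hecke
algebras. We bound them explicitly for every finite Coxeter group. For the
symmetric group $S_n$ and every quantum characteristic $e\ge2$ we show that
\emph{every} prime $\ell$ with $n<\ell<\exp(c\sqrt{n/e})$ is exceptional, where
$c>0$ is an absolute constant. So James' conjecture, also in the formulation of
Geck, fails for each $e$, including the open cases $e=2$ and $e=3$.
\end{abstract}

\maketitle

\section{Introduction}

Neunh\"offer and Scherotzke \cite{NS} write down primitive idempotents of a
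split Frobenius algebra in terms of the matrix coefficients of a projective
indecomposable module. They need a basis adapted to socle and radical, and
their idempotents are orthogonal only modulo the radical. From the denominators
they obtain sufficient conditions for a decomposition map to be trivial. Their
aim is an explicit bound on the characteristic $\ell$ beyond which the
conjecture of James \cite{James} holds for Iwahori-Hecke algebras. Geck's
formulation \cite{Geck} predicts that $\ell>n$ suffices for the symmetric
group $S_n$.

Much has happened since. Geck and M\"uller \cite{GM} treated exceptional
types. Thiel \cite{Thiel} proved that decomposition maps are generically
trivial over noetherian domains. Williamson \cite{Wi} disproved James'
conjecture for symmetric groups, that is, for quantum characteristic $e=\ell$.
His method uses flag varieties of growing rank, and these can also be seen in
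Hecke algebras when $e$ grows with the rank, compare \cite{EL}. Speyer
\cite{Sp} found a counterexample with $(n,e,\ell)=(24,4,7)$ and reports
further ones computed by Mathas. He leaves open whether the conjecture holds
for $e=2$ and for $e=3$.

In this paper we first remove the restrictions from the formula of \cite{NS}
and turn the sufficient conditions into an exact one. We then bound the
exceptional primes from both sides. Our main result, Theorem~\ref{main}, says
that there is a constant $c>0$ with the following property:
\begin{quote}\it
For all $e\ge2$ and all $n$, the decomposition map of the Hecke algebra of
$S_n$ from a root of unity of quantum characteristic $e$ to characteristic
$\ell$ is non-trivial for every prime $\ell$ with $n<\ell<\exp(c\sqrt{n/e})$.
\end{quote}
To our knowledge, no superpolynomial lower bound was known for any fixed $e$.
Our upper bound is doubly exponential, and we do not close the gap.

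The plan of the proof is modelled on \cite{Wi} and its appendix by
Kontorovich, McNamara and Williamson: find a Gram matrix of rank one, evaluate
it by Schubert calculus as an entry of a product of $2\times2$ matrices, and
apply a theorem on thin groups. The construction is different, as it has to
work with only two residues. It was guided by the description of Verma modules
through Laumon spaces \cite{BF,Nak}, but does not use that theory.

Section~\ref{idem} contains the formula for idempotents, and
Section~\ref{decomp} the criterion and the upper bound. In
Section~\ref{quantum} we pass from Hecke algebras to quantum groups.
Section~\ref{patterns} gives a test in terms of Gelfand-Tsetlin patterns,
which we apply in Section~\ref{rankone}. The resulting number is computed in
Section~\ref{integral}. Finally, Section~\ref{james} proves the main theorem.

\section{Primitive Idempotents}
\label{idem}

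Let $(H,\tau)$ be a Frobenius algebra over an arbitrary field $K$. Let $(B_w)$
and $(B_w^\vee)$ be bases with $\tau(B_y^\vee B_w)=\delta_{y,w}$. Modules for
$H$ are right modules.

\begin{Not}[Generators and linear forms]
Let $P_1,\dots,P_t$ be pairwise non-isomorphic projective indecomposable
modules with heads $V_a$ and socles $S_a$. The $S_a$ are simple and pairwise
non-isomorphic. The multiplicity $d_a$ of $P_a$ in $H\cong H^*$ is the
dimension of $V_a$ over $\End_H(V_a)$ and also that of $S_a$ over
$\End_H(S_a)$. Choose any $p_{a,1},\dots,p_{a,d_a}\in P_a$ that map to an
$\End_H(V_a)$-basis of $V_a$, and any linear forms
$\lambda_{a,1},\dots,\lambda_{a,d_a}$ on $P_a$ that restrict to an
$\End_H(S_a)$-basis of $S_a^*$.
\end{Not}

We call elements $e_{a,i,j}$ a {\bf system of matrix units} if
$e_{a,i,j}e_{b,k,l}=\delta_{a,b}\delta_{j,k}e_{a,i,l}$ and
$e_{a,i,i}H\cong P_a$. It is {\bf complete} if $\sum e_{a,i,i}=1$.

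\begin{theorem}[Primitive idempotents]
\label{formula}
Set
\[ u_{a,i,j}:=\sum_w\lambda_{a,i}(p_{a,j}B_w)B_w^\vee
   \quad\mbox{and}\quad u:=\sum_{a,i}u_{a,i,i}. \]
\begin{enumerate}
\item There is $g\in K[X]$ with $g(u)u^2=u$, and for any such $g$ the elements
$e_{a,i,j}:=g(u)u_{a,i,j}$ form a system of matrix units.
\item If all projective indecomposable modules are used, then $u$ is invertible
and the system $e_{a,i,j}=u^{-1}u_{a,i,j}$ is complete. Every complete system
arises in this way.
\end{enumerate}
\end{theorem}
\proofbeg
For $\lambda\in P_a^*$ put $\hat\lambda(p):=\sum_w\lambda(pB_w)B_w^\vee$. Then
$\tau(\hat\lambda(p)h)=\lambda(ph)$ for all $h\in H$, so
$\hat\lambda:P_a\to H$ is a module homomorphism. Let $M:=\bigoplus P_a^{d_a}$
and define
\[ \Psi:H\to M,\ h\mapsto(p_{a,j}h)_{a,j},\qquad
   \Theta:M\to H,\ (x_{a,i})\mapsto\sum\hat\lambda_{a,i}(x_{a,i}). \]
By the density theorem $\Psi$ is onto modulo the radical, hence onto. A simple
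submodule of $M$ has the form $\{(\phi_i(s))_i\mid s\in S_a\}$ with
$\phi_i\in\End_H(S_a)$ not all zero. If $\Theta$ killed it, applying $\tau$
would give $\sum_i\lambda_{a,i}\circ\phi_i=0$. So $\Theta$ is injective.

If all $P_a$ are used, both maps are bijective by dimension. In general
$A:=\Psi\Theta$ is therefore a diagonal block of an automorphism, for a
decomposition into two modules without a common summand. So $A$ is invertible.

Let $\pi_{a,i,j}\in\End_H(M)$ move the component $(a,j)$ to the place $(a,i)$
and kill the others. Left multiplication by $u_{a,i,j}$ is
$\Theta\pi_{a,i,j}\Psi$, and that by $u$ is $\Theta\Psi$. Hence $g(u)u^2=u$
means $g(A)=A^{-1}$, and then $e_{a,i,j}$ acts as
$\Theta A^{-1}\pi_{a,i,j}\Psi$. This proves (1) and the first claim of (2). A
given complete system is recovered from $P_a=e_{a,1,1}H$ and
$p_{a,j}=e_{a,1,j}$, since then $\Psi(e_{a,i,j})=\pi_{a,i,j}\Psi(1)$.
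\pend

\textbf{Remark:} For $t=1$, a splitting field and the adapted bases of
\cite{NS}, the $u_{1,i,i}$ are the elements called $\tilde e_i$ there. Then
$u^2-u\in\rad(H)$, and one can take $g=\sum_{s<r}(1-X)^s$ if $\rad(H)^r=0$.
So the same data already give exactly orthogonal idempotents, with no new
denominators.

\section{Application to decomposition maps}
\label{decomp}

Let $R$ be the ring of integers of a number field $K$, and let $\p$ be a prime
of $R$ above $\ell$ with residue field $k_\p$. Let $\Oh$ be the completion of
$R$ at $\p$ and $\hat K$ its field of fractions. Let $H$ be an $R$-algebra with
a finite basis $(B_w)$ such that $KH$ and $k_\p H$ are split. The decomposition
map $d_\p$ is {\bf trivial} if it induces a bijection on the classes of simple
modules.

\begin{theorem}[Exact criterion]
\label{criterion}
Let $\chi$ be the sum of the irreducible characters of $KH$. The following are
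equivalent:
\begin{enumerate}
\item The map $d_\p$ is trivial.
\item Some complete system of matrix units of $\hat KH$ lies in $\Oh H$.
\item The matrix $(\chi(B_xB_y))$ has the same rank over $K$ and over $k_\p$.
\end{enumerate}
Condition {\rm(3)} for the regular character in place of $\chi$ also
implies {\rm(1)}.
\end{theorem}
\noindent For a Frobenius algebra, (2) says that the formula of
Theorem~\ref{formula} is integral for some choice of the data over $\hat K$.
Condition (3) is a form of the criterion by dimensions of radicals in
\cite{Geck,Thiel}, and is close to the discriminant ideals of \cite{BY}.

\smallskip
\proofbeg
Assume (1) and lift a complete system of $k_\p H$ to $\Oh H$. By Brauer
reciprocity (see \cite[Section 5]{NS}) the modules $e_{a,1,1}\hat KH$ are
indecomposable and pairwise non-isomorphic. This gives (2). If (2) holds, the
$e_{a,i,j}$ act as a full matrix ring on a lattice in $V_a$ and as zero on the
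other simple modules. So the reductions are simple and pairwise
non-isomorphic. Every simple $k_\p H$-module occurs in some reduction, and (1)
follows.

Let $V$ and $L$ run through the simple modules of $KH$ and $k_\p H$, with
decomposition numbers $d_{VL}$. The rank of the form attached to a linear
combination of irreducible characters is the sum of the squared degrees of
those that occur. So for $\chi$, and for the regular character, the rank over
$k_\p$ is at most
\[ \sum_L(\dim L)^2\le\sum_{V,L}d_{VL}(\dim L)^2\le\sum_V(\dim V)^2, \]
and the right hand side is the rank over $K$. Equality forces (1), and (1)
gives equality for $\chi$.
\pend

Now let $W$ be a finite Coxeter group and $\zeta$ a root of unity such that
$\zeta^2$ has order $e\ge2$. Let $\Ha(W)$ be the Iwahori-Hecke algebra with
$T_s^2=1+(\zeta-\zeta^{-1})T_s$, over a number field large enough for the above
splitting assumptions. We call a prime $\ell\nmid2e$ {\bf exceptional} if
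$d_\p$ is non-trivial for some $\p$ above $\ell$.

\begin{theorem}[Upper bound]
\label{upper}
If $\nu$ is the length of the longest element of $W$, then the product of all
exceptional primes is at most $(|W|^{3/2}\,9^\nu)^{e|W|}$.
\end{theorem}
\proofbeg
In the regular representation $T_s$ acts by blocks
$\left(\begin{smallmatrix}0&1\\1&\zeta-\zeta^{-1}\end{smallmatrix}\right)$, so
it has norm at most $3$ in every complex embedding. The regular character
therefore takes on $T_xT_y$ a value in $\Z[\zeta]$ whose conjugates are bounded
by $|W|9^\nu$. Take a non-zero minor of maximal size in the matrix of these
values. By Hadamard's inequality and $[\Q(\zeta):\Q]\le e$, its norm is at most
the stated number. By Theorem~\ref{criterion} every exceptional prime divides
this norm.
\pend

Fiebig \cite{Fie} obtained a bound for Lusztig's conjecture by a similar
estimate of minors.

\section{Passing to the quantum group}
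\label{quantum}

Let $\F$ be $\hat K$ or $k_\p$. We consider finite-dimensional modules for
Lusztig's form of $U_q(\gl_N)$, specialised at $\zeta\in\F$. The generators are
$E_k,F_k$, their divided powers and the torus, and $V$ is the natural module.
We write $\Delta_\F(\lambda)$, $\nabla_\F(\lambda)$ and $L_\F(\lambda)$ for the
Weyl, dual Weyl and simple modules. Put $\delta:=(N-1,\dots,1,0)$ and
$\sigma:=(e-1)\delta$. We use the following standard facts, see
\cite[Chapters 3 and 4]{Donkin} and \cite{DPS}.
\begin{enumerate}
\item[(a)] The polynomial modules of degree $n$ form a highest weight category
with a duality. Its projective covers satisfy
$(P(\nu):\Delta(\mu))=[\Delta(\mu):L(\nu)]$.
\item[(b)] The module $V^{\otimes n}$ is tilting, and every simple polynomial
module of degree $n$ is a composition factor of it. The algebra $\F\Ha(S_n)$
maps onto its endomorphism ring.
\item[(c)] If $\Ext^1(L(\mu),L(\nu))\ne0$, then $\mu+\delta$ and $\nu+\delta$
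agree modulo $e$ up to order.
\item[(d)] The module $\St:=\Delta(\sigma)$ is simple. For dominant $\kappa$,
the module $L(\sigma+e\kappa)$ is the tensor product of $\St$ with the
Frobenius twist of the simple $GL_N(\F)$-module of highest weight $\kappa$.
\end{enumerate}
The shift by the Steinberg weight in the next proof goes back to Donkin and
Erdmann, and to Leclerc \cite{Lec} for Hecke algebras in characteristic $0$.

\begin{lemma}[From Hecke algebras to simple characters]
\label{transfer}
Let $\ell>n$ and let $d_\p$ be trivial for $\Ha(S_n)$. Then $L_{\hat K}(\nu)$
and $L_{k_\p}(\nu)$ have the same character for every partition $\nu$ of $n$
with $N$ parts and $\nu_N\ge(e-1)(N-1)$.
\end{lemma}
\proofbeg
First let $\mu$ be dominant with $\mu_1-\mu_N+N-1\le2n$. We claim that
$\Ext^1(\St,L(\mu))=0$. By (c) we may assume $\mu=\sigma+e\kappa$. Then
$\kappa_1-\kappa_N+N-1<\ell$, so the classical Weyl module for $\kappa$ is
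simple. By (d) and Weyl's formula $L(\mu)=\nabla(\mu)$, and the claim follows.

In particular $\St$ is a summand of $V^{\otimes|\sigma|}$. Put
$m:=n-|\sigma|$. If $Y$ and $M$ are polynomial of degrees $m$ and $n$, the claim
applies to all composition factors of $M\otimes Y^*$. Hence $\St\otimes Y$ is
projective in the polynomial category. It is thus the direct sum of the modules
$\St\otimes L$ with $L$ a composition factor of $Y$, and each of these is a
summand of $Q:=\St\otimes V^{\otimes m}$. For $\nu$ as in the statement,
$Y:=\St^*\otimes L(\nu)$ is polynomial and $\St\otimes Y$ maps onto $L(\nu)$. So
$P(\nu)$ is a summand of $Q$, and $Q$ is a projective summand of
$V^{\otimes n}$.

By the proof of Theorem~\ref{criterion}, the identity of $\Oh\Ha(S_n)$ is a sum
of orthogonal idempotents that are primitive over both fields. By (b) the
indecomposable summands of $V^{\otimes n}$ therefore have the same characters
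over both fields. The characters of indecomposable tilting modules are linearly
independent, so the same holds for the summands of $Q$. Now $\nu$ is the
smallest weight in a Weyl filtration of $P(\nu)$. Hence $P(\nu)$ has the same
character over both fields, and by (a) the numbers $[\Delta(\mu):L(\nu)]$
agree. The set of these $\nu$ is closed downwards in the dominance order, and
the lemma follows.
\pend

A {\bf word} is a vector $F_{k_1}\cdots F_{k_r}v_\lambda$, where $v_\lambda$ is
the highest weight vector. We use the contravariant form for which $E_k$ and
$F_k$ are adjoint and $\langle v_\lambda,v_\lambda\rangle=1$. Its Gram matrix on
words at $q=\zeta$ depends only on $\lambda$ modulo $2e$.

\begin{lemma}[Words suffice]
\label{words}
If $\lambda_i-\lambda_{i+1}<e$ for all $i$, then the dimension of a weight space
of $L_\F(\lambda)$ is the rank over $\F$ of the Gram matrix on the words of
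that weight.
\end{lemma}
\proofbeg
We show that the words span $\Delta_\F(\lambda)$. The vector
$F_i^{(r)}v_\lambda$ is a multiple of a word for $r<e$ and zero for $r\ge e$.
For $|i-j|=1$ the Serre relation gives
\[ F_i^{(r)}F_j=q^rF_jF_i^{(r)}+(F_iF_j-qF_jF_i)F_i^{(r-1)}, \]
and otherwise $F_i^{(r)}$ and $F_j$ commute. By induction on the length of a
word, the span of the words is stable under all $F_i^{(r)}$.
\pend

\section{Gelfand-Tsetlin patterns}
\label{patterns}

Fix $N\ge2$ and {\bf types} $s_1,\dots,s_N\in\{0,1\}$, and assume
$\ell>4eN^2$. Let $\lambda$ be the partition with
\begin{equation}\label{lambda}
 \lambda_N<e,\qquad\lambda_j-\lambda_{j+1}<e,\qquad j-\lambda_j\equiv s_j\pmod e.
\end{equation}
Choose $\mu\equiv\lambda\pmod{2e}$ with $N+2e\le\mu_j-\mu_{j+1}<N+4e$. Put
$q:=\zeta(1+t)\in\Oh[[t]]$, and consider the simple module of highest weight
$\mu$ over the field of fractions of $\Oh[[t]]$.

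We describe a Gelfand-Tsetlin pattern $P$ by its entries $\mu_j-h_{kj}$ for
$j\le k\le N$. Put $l_j:=\mu_j-j$ and $l_{kj}:=l_j-h_{kj}$. The {\bf holes} of
row $k$ are the integers
\[ l_j,\ l_j-1,\ \dots,\ l_j-h_{kj}+1\qquad(j\le k), \]
and those for a fixed $j$ form the $j$-th {\bf string}. The {\bf colour} of an
integer $a$ is $-a$ modulo $e$. So the $j$-th string starts with colour $s_j$,
and the colours increase along it. We only use weights for which each row has
at most $N+2e$ holes. Then the only conditions on a pattern are
$h_{kj}\ge h_{k+1,j}$ and $h_{Nj}=0$. All differences of holes and of numbers
$l_{kj}$ are smaller than $\ell$. For such a difference $a\ne0$, the element
$q^{2a}-1$ is a unit if $e\nmid a$. If $e\mid a$, it is $2at+O(t^2)$, which is
$t$ times a unit.

The Gelfand-Tsetlin basis \cite{Jimbo,UTS} is orthogonal. In it, $F_k$ adds the
hole $l_{kj}$ to row $k$ and $E_k$ removes the hole $l_{kj}+1$, with
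coefficients
\[ \frac{\prod_{i<k}[l_{k-1,i}-l_{kj}]}{\prod_{i\ne j}[l_{ki}-l_{kj}]}
 \qquad\mbox{and}\qquad
 -\frac{\prod_{i\le k+1}[l_{k+1,i}-l_{kj}]}{\prod_{i\ne j}[l_{ki}-l_{kj}]}, \]
where $[a]=(q^a-q^{-a})/(q-q^{-1})$. Let $\xi_P$ be the basis vector of $P$
multiplied by $q^{-a}$ for each hole $a$ in each row. Put
$\Pi_k(z):=\prod_{j\le k}(z-q^{2l_{kj}})$. Up to units depending only on $k$
and the weight, the coefficients of $F_k$ and $E_k$ in the basis $(\xi_P)$ are
\begin{equation}\label{GT}
 \Res_{z=q^{2l_{kj}}}\frac{\Pi_{k-1}(z)}{\Pi_k(z)}\qquad\mbox{and}\qquad
 q^{-4l_{kj}}\Res_{z=q^{2l_{kj}}}\frac{\Pi_{k+1}(z)}{\Pi_k(z)}.
\end{equation}

Let $\Lambda$ be the $\Oh[[t]]$-span of the words. For $g\in\Oh[[t]][z]$ let
$F_k[g]$ act like $F_k$, with the extra factor $g(q^{2a})$ on the term that adds
the hole $a$.

\begin{lemma}[The lattice of words]
\label{lattice}
The lattice $\Lambda$ is stable under $F_k[g]$, and under the operator that
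multiplies $\xi_P$ by the sum of $g(q^{2a})$ over the holes $a$ of row $k$. For
$w=\sum w_P\xi_P\in\Lambda$ we have $\sum_Pw_P\in\Oh[[t]]$.
\end{lemma}
\proofbeg
The quantum Casimir element $C_k$ of $U_q(\gl_k)$ is a polynomial over
$\Z[q^{\pm1}]$ in the $E_i$, $F_i$ and $K_i^{\pm1}$, and it acts on $\xi_P$ by
$\sum_jq^{2l_{kj}}$, see \cite{RTF,GZB}. So it preserves $\Lambda$. We have
$[C_k,F_k[g]]=(q^{-2}-1)F_k[zg]$, and $q^{-2}-1$ is a unit. This gives the first
claim. The second operator kills $v_\mu$, commutes with $F_i$ for $i\ne k$, and
has commutator $F_k[g]$ with $F_k$. Finally, the residues of $\Pi_{k-1}/\Pi_k$
add up to $1$, so the sum of the coordinates of a word is a unit.
\pend

By the Chinese remainder theorem there is a polynomial $g_i$ that is $1$ at the
relevant $q^{2a}$ with $a$ of colour $i$, and $0$ at the others. Put
$\epsilon_i:=\zeta^{2i}z-1$. Its value at such a hole $a$ is $2at+O(t^2)$.

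Prescribe the number $h_k^i$ of holes of colour $i$ in row $k$ for all $i$ and
$k$, and let $\Pa$ be the set of these patterns. A {\bf polynomial} on $\Pa$ is
a rational polynomial in the holes that is symmetric in those of the same row
and colour.

\begin{lemma}[A test]
\label{test}
Suppose that for some $D$ the following holds.
\begin{enumerate}
\item Every function $\Pa\to\Q$ is a polynomial of degree at most $D$, and the
polynomials of degree less than $D$ have codimension at most $1$.
\item There is $v\in\Lambda$, supported on $\Pa$, such that all
$t^{-D}\langle v,\xi_P\rangle$ lie in $\Oh[[t]]$ and some $t^Dv_P$ is a unit.
\item The value $C$ of $\langle v,v\rangle$ at $t=0$ is a non-zero element of
$\p\Oh$.
\end{enumerate}
Then $L_{\hat K}(\lambda)$ and $L_{k_\p}(\lambda)$ have different characters.
\end{lemma}
\proofbeg
By Lemma~\ref{lattice} the operators that count the holes of a given row and
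colour preserve $\Lambda$. Their eigenvalues are distinct modulo $\ell$, so the
orthogonal projection onto $\Pa$ preserves $\Lambda$.

Let $0\ne w\in\Lambda$ be supported on $\Pa$. Let $t^{-r}$ be the lowest power of
$t$ in its coordinates, with coefficient vector $\bar w\ne0$. Apply
Lemma~\ref{lattice} to products of the operators given by the $g_i\epsilon_i^j$.
As power sums generate the symmetric polynomials, we get
$\sum_Pf(P)\bar w_P=0$ for every polynomial $f$ of degree less than $r$. By (1)
we have $r\le D$, and the reductions of all $t^Dw$ modulo $t$ lie on one line.
By (2) they are multiples of that of $t^Dv$ by elements of $\Oh$. Hence
$\langle v,w\rangle\in C\Oh$ at $t=0$, for all $w\in\Lambda$.

If the characters agreed, then by Lemma~\ref{words} the weight space of
$\Lambda/t\Lambda$ containing $v$ would be unimodular modulo its radical. There
$v$ would be divisible by $C$. So $C^2$ would divide $C$, contrary to (3).
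\pend

\section{A Gram matrix of rank one}
\label{rankone}

\begin{Not}[The set of patterns]
\label{data}
Let $Z,J\subseteq\{1,\dots,m\}$ satisfy $|Z|=|J|$, $1\in Z$ and
$\sum_{j\in J}j-\sum_{z\in Z}z=2m-6$. Put $N:=2m+4$. Let $s_k=1$ for
$m\le k\le2m+1$, and $s_k=0$ otherwise. The number $h_k^0=r_k$ of holes of colour
$0$ is
\[ r_k:=|Z\cap[m+1-k,m]|\quad(k\le m+1),\qquad
   r_{m+1+i}:=|J\cap[i+1,m]|\quad(i\ge1). \]
For each colour $i\ne0$ let $h_k^i$ be $0$ for $k<m$, $1$ for $k=m$, and $2$ for
$m<k<N$. Finally put
\[ D_k:=\begin{cases}r_k(r_{k-1}+1-r_k)&\mbox{if }k\le m+1,\\
   2+r_k(r_{k-1}-r_k)&\mbox{if }m+1<k\le2m+1,\end{cases} \]
and $D:=\sum_kD_k=2m+\sum_{z\in Z}z$.
\end{Not}

For $P\in\Pa$ let $X_k$ and $Y_k$ be the sets of holes of colours $0$ and $1$ in
row $k$. They determine the row. A string of type $0$ has at most one hole. A
string of type $1$ has length $0$, $e-1$, $e$, $2e-1$ or $2e$, because the
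colours $1$ and $e-1$ occur equally often. We call a row {\bf long} if one of
the last two lengths occurs, and {\bf short} otherwise. The rows $2m+1$, $2m+2$
and $2m+3$ are equal and short.

\begin{lemma}[Interpolation]
\label{interpol}
Condition {\rm(1)} of Lemma~\ref{test} holds.
\end{lemma}
\proofbeg
We build a pattern by choosing $Y_1,X_1,Y_2,X_2,\dots$ in turn. At each choice
we order the options. To each option we attach a polynomial that vanishes at
the earlier options and not at this one. The product of these polynomials along
$P$ vanishes at all lexicographically earlier patterns and not at $P$. So the
products form a basis of the functions on $\Pa$. It suffices to show that their
degrees are at most $D$, with equality at most once.

\emph{The choice of $X_k$.} Here $X_k$ is a subset of a set of admissible
integers, of which $b\le2$ belong to strings of type $1$. It must contain $f$
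prescribed elements among these, where $f=1$ if row $k$ is long and $f=0$
otherwise. List the remaining admissible integers as $\alpha_1,\alpha_2,\dots$,
with those of type $1$ last. To the subset with indices $i_1<i_2<\cdots$ attach
the factorial Schur polynomial
\[ \det\Big(\prod_{j<i_u}(x_v-\alpha_j)\Big)_{u,v}\Big/\prod_{u<v}(x_v-x_u). \]
It has the required property for the lexicographic order. Its degree is the
number of pairs in which an omitted element precedes a chosen one.

\emph{The choice of $Y_k$.} There is a choice only for $m+1\le k\le2m+1$. The
options with $Y_k\ne Y_{k-1}$ all contain $l_k$, and they are distinguished by
the sum of their elements. There are at most two short ones and one long one.
We list the short ones first. If one of them empties a string of length $e-1$,
we begin with it. Newton interpolation in the sum gives polynomials of degrees
$0,1,2$ in this order. The option $Y_k=Y_{k-1}$, which exists for $k>m+1$, comes
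last and gets $\prod_{y\in Y_k}(y-l_k)$, of degree $2$.

\emph{Degrees.} For $k\le m$ the degree in row $k$ is at most $D_k$, with
equality for one option. Let $\rho_k$ be the number of elements of $X_k$ in
strings of type $1$, and put $\Phi_k:=(2-\rho_k)(r_k-\rho_k)$. In row $m+1$ the
degree for $Y_{m+1}$ is $f$. The degree for $X_{m+1}$ is at most $r_{m+1}-f$ if
$\rho_{m+1}=2$, and at most $1-f$ if $\rho_{m+1}=1$. So this row contributes at
most $D_{m+1}-\Phi_{m+1}$.

Now let $m+1<k\le2m+1$. Write $r,\rho$ for the numbers of row $k-1$ and
$r',\rho'$ for those of row $k$. Put
\[ c:=r-r',\qquad a:=(r-\rho)-(r'-\rho'),\qquad\kappa:=b-\rho. \]
Then $a,c\ge0$, $0\le\kappa\le2-\rho$ and $\rho'=\rho+a-c$. The degree for $X_k$
is at most
\[ (r'-f)a+(\rho'-f)(b-\rho')=(r'-\rho')a+(\rho'-f)(\kappa+c), \]
whereas
\[ r'c+\Phi_{k-1}-\Phi_k=(r'-\rho')a+\rho'c+(2-\rho)a. \]
The first number exceeds the second by at most $\kappa(\rho-f)$. If $d$ is the
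degree for $Y_k$, then row $k$ contributes at most
\[ D_k+\Phi_{k-1}-\Phi_k+\omega,\qquad\omega:=d-2+\kappa(\rho-f). \]
If $Y_k=Y_{k-1}$, then $\kappa=0$ and $\omega=0$. If row $k$ is long, then
$\kappa(\rho-1)\le0$ and $\omega\le0$. In the remaining case $d\le1$, and
$\kappa\rho=0$ unless $\kappa=\rho=1$. The latter means that a string of length
$e-1$ was emptied or that row $k-1$ is long, and then $d=0$. So $\omega\le-1$ in
the remaining case.

Since $\Phi_{2m+1}=0$, the total degree is at most $D$. Suppose that it equals
$D$. Row $2m+1$ is short, so by downward induction all rows are short and
$Y_k=Y_{m+1}$ for $k>m+1$. For such patterns each row $k$ contributes at most
$D_k$, with equality for exactly one choice of $X_k$.
\pend

We now define the vector $v$. For a colour $i$ and a row $k$ with $h=h_k^i$,
consider the operator
$F_k[g_i\epsilon_i^{h-1}]\cdots F_k[g_i\epsilon_i]F_k[g_i]$. Apply these
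operators to $v_\mu$ for $i=1,2,\dots,e-1,0$ in this order, and for each $i$ in
the order $k=1,\dots,N-1$. The result $v$ lies in $\Lambda$. It is supported on
the patterns in $\Pa$ with only short rows, since colour $0$ comes last.

We also need two towers of Grassmann bundles. Let $\X_0=0$, and for
$k\le2m+1$ let $\X_k$ be the universal quotient of rank $r_k$ of
$\X_{k-1}\oplus\mathbf1$. Let $\Y_0$ be trivial of rank $2$, and for $i\le m$ let
$\Y_i$ be the universal quotient of rank $2$ of $\Y_{i-1}\oplus\mathbf1$. Let
$\eta_i$ be the first Chern class of the kernel. On the product of the two
towers put
\begin{equation}\label{defI}
 I(Z,J):=\int c_2(\Y_m)^3\prod_{i=1}^m\Big(\prod_{x\in\X_{m+i}}(x-\eta_i)
 \prod_{x\in\X_{m+1+i}}(x-\eta_i)\Big)\in\Z,
\end{equation}
where $x$ runs through Chern roots.

\begin{lemma}[The norm of $v$]
\label{norm}
The vector $v$ satisfies condition {\rm(2)} of Lemma~\ref{test}, and
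$\langle v,v\rangle$ at $t=0$ is a unit times $I(Z,J)$.
\end{lemma}
\proofbeg
Write $[A|B]:=\prod_{a\in A,b\in B}(a-b)$. Let $H_k^i$ be the set of holes of
colour $i$ in row $k$. Let $\pi_k^i(x)$ be the product of the $x-l_{kj}$ with
$l_{kj}$ of colour $i$. Telescoping along the strings gives
\[ \pi_k^i(x)=\frac{[x|H_k^{i-1}-1]}{[x|H_k^i]}\prod_{j\le k,\ s_j=i}(x-l_j). \]
By (\ref{GT}), the leading terms of the coefficients with which $F_k$ adds and
$E_k$ removes a hole $a$ of colour $i$ are
\[ \Res_{x=a}\pi_{k-1}^i/\pi_k^i\qquad\mbox{and}\qquad
   \Res_{x=a-1}\pi_{k+1}^{i+1}/\pi_k^{i+1}. \]
Here we omit $t$ to the power of the degree of the expression, and a unit that
depends only on $k$, $i$ and the numbers of holes of each colour in each row.

Let $x_j$ be the first integer of colour $0$ in the direction of the $j$-th
string, so $x_j=l_j-s_j(e-1)$. Take a pattern with short rows. For the rest of
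the proof we lower the elements of $Y_k$ by $e-1$, so that
$X_k,Y_k\subseteq\{x_1,\dots,x_k\}$. Put
\[ B_k:=(X_{k-1}\cup\{x_k\})\setminus X_k,\qquad
 A_k:=\begin{cases}(Y_{k-1}\cup\{x_k\})\setminus Y_k&\mbox{if }s_k=1,\\
 \emptyset&\mbox{if }s_k=0.\end{cases} \]

While we add the holes of colour $i$ to row $k$, we have
$\pi_{k-1}^i/\pi_k^i=G(x)[x|H_k^i]$ with a fixed function $G$. Up to a shift of
$x$, it is
\[ \frac1{[x|Y_k\cup A_k]}\quad(i=1),\qquad\frac1{[x|Y_k]}\quad(1<i<e),\qquad
   \frac{[x|A_k]}{[x|X_k\cup B_k]}\quad(i=0). \]
Summing over the orders in which the holes are added turns the powers of
$\epsilon_i$ into a Vandermonde determinant. The result is
$\pm\prod_{a\ne a'}(a-a')\prod_a\Res_aG$. Therefore, up to a unit independent
of $P$,
\begin{equation}\label{vP}
 v_P=t^{-D}\Big(\prod_k\frac{[X_k|A_k]}{[Y_k|A_k]\,[X_k|B_k]}+O(t)\Big).
\end{equation}
The leading coefficient is a unit, and patterns with short rows exist (take
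$Y_k=Y_{m+1}$ throughout).

To compute $\langle v,\xi_P\rangle$ we remove the holes in the opposite order,
using the adjoint operators. While we remove those of colour $i$ from row $k$,
the quotient $\pi_{k+1}^{i+1}/\pi_k^{i+1}$ at $x-1$ is $G'(x)/[x|H_k^i]$. Here
$G'=[x|A_{k+1}+e]$ for $i=0$, and $G'=x-1-x_{k+1}$ for $i=e-1$ and $s_{k+1}=0$.
In all other cases $G'=1$. Now the Vandermonde determinant cancels, and the sum
over the orders is $\pm\prod_aG'(a)$. So, again up to a unit independent of $P$,
\begin{equation}\label{vxi}
 \langle v,\xi_P\rangle=t^D\Big(\prod_k[X_{k-1}|A_k+e]
 \prod_{k=N-2}^N[Y_{k-1}|x_k]+O(t)\Big).
\end{equation}
The exponent is $\sum_{j\in J}j+6=D$ by Notation~\ref{data}. This proves (2).

Multiply (\ref{vP}) by (\ref{vxi}) and sum over $P$. We may extend the sum to
all sequences of subsets $X_k\subseteq X_{k-1}\cup\{x_k\}$, with $Y_k$ chosen
likewise for $s_k=1$. Indeed, a sequence that is not a pattern has
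$X_k\cap A_k\ne\emptyset$ for some $k$. The extended sum is the fixed point
formula for an equivariant version of (\ref{defI}), with the $x_k$ and $e$ as
equivariant parameters. The degree of the integrand is the dimension, so the
parameters do not matter.
\pend

\section{Evaluating the integral}
\label{integral}

Let $\psi_i(x):=x^2-c_1(\Y_i)x+c_2(\Y_i)$, so that
$(x-\eta_i)\psi_i=x\psi_{i-1}$. Fix $z\ge1$. Put $G_i:=x^{3-z+i}$ for $i\le z$.
For $i>z$ let $G_i$ be the remainder of $xG_{i-1}$ modulo $\psi_{i-1}\psi_i$.
Let $\gamma(z,j)$ be the coefficient of $x^3$ in $G_j$. It vanishes for $j<z$.

\begin{lemma}[Integrating over the first tower]
\label{det}
We have
\[ I(Z,J)=\pm\int c_2(\Y_m)^3\det\big(\gamma(z,j)\big)_{z\in Z,\,j\in J}, \]
where the integral is over the second tower.
\end{lemma}
\proofbeg
Write $f_1\wedge\dots\wedge f_r$ for the symmetric polynomial
$\det(f_a(x_b))/\prod_{a<b}(x_b-x_a)$ in the Chern roots of $\X_k$. Write
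$[\ ]_+$ and $[\ ]_-$ for the parts with non-negative and negative powers of
$x$. By Laplace expansion, the push-forward from $\X_k$ to $\X_{k-1}$ acts as
follows, up to a fixed sign.
\begin{itemize}
\item If $r_k=r_{k-1}$, it replaces each $f_a$ by $[f_a/x]_+$.
\item If $r_k=r_{k-1}-1$, it does the same and adds the factor $1$.
\item If $r_k=r_{k-1}+1$, it sets one variable to $0$. So it kills a wedge of
monomials unless $x^0$ occurs, and then it deletes $x^0$ and divides the
others by $x$.
\end{itemize}
Integrate over the rows $m+1+i$ for $i=m,\dots,1$. Step $i$ replaces each
factor $f$ by $(x-\eta_i)[(x-\eta_i)f/x]_+$, and adds the factor $x-\eta_i$ if
$i\in J$. We obtain $\bigwedge_{j\in J}f_j$, where $f_j$ arises from $x-\eta_j$
by the steps $j-1,\dots,1$. By the definition of the $r_k$, the remaining rows
extract the coefficient of $\bigwedge_{z\in Z}x^z$. It remains to show that the
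coefficient of $x^z$ in $f_j$ is $\gamma(z,j)$.

We work with Laurent series in $x^{-1}$ and transpose the steps under the
residue pairing. The coefficient is then $\Res\,(x-\eta_j)\phi_{j-1}$, where
\[ \phi_0=x^{-z-1},\qquad
   \phi_i=\frac{x-\eta_i}{x}\,[(x-\eta_i)\phi_{i-1}]_-. \]
We claim that $\phi_i=G_i/\psi_i^2$. This holds for $i=0$. If it holds for
$i-1$, then $(x-\eta_i)\phi_{i-1}=xG_{i-1}/(\psi_{i-1}\psi_i)$. Its negative
part is $G_i/(\psi_{i-1}\psi_i)$, whose residue is $\gamma(z,i)$. Multiplying by
$(x-\eta_i)/x=\psi_{i-1}/\psi_i$ proves the claim and the lemma.
\pend

Put $M_2:=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and
$M_4:=\left(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\right)$.

\begin{lemma}[Products of matrices]
\label{matrices}
For all $\varepsilon_1,\dots,\varepsilon_p\in\{2,4\}$ there are $m\le26(p+1)$ and
$Z,J$ as in Notation~\ref{data} with
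$I(Z,J)=\pm4^{p+1}(M_{\varepsilon_1}\cdots M_{\varepsilon_p})_{1,1}$.
\end{lemma}
\proofbeg
Put $(H_1,\dots,H_{2p+2}):=(3,\varepsilon_1,3,\dots,\varepsilon_p,3,0)$. Let
$n_1:=1$, and $n_a:=(H_{a-1}-H_a+11)/2\le7$ for $a\ge2$. Cut $\{1,\dots,m\}$
into consecutive intervals of lengths
\[ 2,\ n_1+4,\ 2,\ n_2+4,\ \dots,\ 2,\ n_{2p+2}+4, \]
which defines $m$. From an interval of length $2$ put the first element into $Z$
and the second into $J$. From a longer interval put the first four elements
into $Z$ and the last four into $J$. Then
$2m-\sum_Jj+\sum_Zz=\sum_a(11-2n_a)=6$, as required.

The matrix $(\gamma(z,j))$ is block triangular with respect to these intervals.
An interval $\{z,z+1\}$ contributes
$\gamma(z,z+1)=c_1(\Y_z)+c_1(\Y_{z+1})$. Consider an interval
$\{z,\dots,z+n+3\}$. The polynomials $G_z$ belonging to its four elements of $Z$
are $x^3,x^2,x,1$. They pass to $G_{z+n}$ through the companion matrices of
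$\psi_{i-1}\psi_i$ for $z<i\le z+n$. The coefficients of $x^3$ in
$G_{z+n},\dots,G_{z+n+3}$ depend unitriangularly on the four coefficients of
$G_{z+n}$. So this interval contributes
\[ \prod_{i=z+1}^{z+n}c_2(\Y_{i-1})\,c_2(\Y_i). \]

Expanding the sums gives $4^{p+1}$ integrals $\int c_2(\Y_m)^3\prod_iy_i$, where
$y_i$ is a monomial in the Chern classes of $\Y_i$. We integrate from $i=m$
downwards in the basis of Schur classes $s_{a,b}$, and record $h:=a-b\ge0$.
Multiplication by $c_1$ changes $h$ by $\pm1$, and multiplication by $c_2$
preserves it. The push-forward sends $s_{a,b}$ to $s_{a-1,b-1}$, or to $0$ if
$b=0$. Just before multiplication by $y_i$ the class has degree
$\Sigma_i:=2i-\sum_{j\le i}\deg y_j$. So the integral counts the walks of $h$
from $0$ to $0$ that satisfy $0\le h\le\Sigma_i$ at each time $i$.

Now read a walk forwards. In an interval of length $2$ it makes one step. There
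$\Sigma$ grows at each time and by $3$ in total, so the bound imposes nothing
new. In the $a$-th longer interval $h$ is constant, and $\Sigma$ first drops by
$2(n_a-1)$ and then rises by $6$. By induction its minimum there is $H_a$. So
each of the integrals counts the sequences $0=h_0,h_1,\dots,h_{2p+2}$ with
$|h_a-h_{a-1}|=1$ and $0\le h_a\le H_a$. At odd times $h_a\in\{1,3\}$. The
transfer matrix for two steps with intermediate bound $\varepsilon$ is
$M_\varepsilon$, and $h_1=h_{2p+1}=1$.
\pend

\section{An application to James' conjecture}
\label{james}

James' conjecture \cite[Section 4]{James} predicts that $d_\p$ is trivial for
$\Ha(S_n)$ whenever $e\ell>n$. Geck's version \cite[(3.4)]{Geck}, as stated in
\cite[Section 7]{NS}, predicts this for $\Ha(W)$ when $\ell\nmid|W|$ and
$k_\p=\F_\ell$. Note that $e$ denotes the order of $\zeta^2$ here.

\begin{lemma}[Every large prime divides a short product]
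\label{expander}
There are constants $\ell_0$ and $c_1$ such that every prime $\ell>\ell_0$
divides $(M_{\varepsilon_1}\cdots M_{\varepsilon_p})_{1,1}$ for some product with
$p\le c_1\log\ell$.
\end{lemma}
\proofbeg
The matrices $M_2$ and $\frac13M_4^2$ are hyperbolic and have four distinct
eigenlines. So they generate a subgroup of $SL_2(\Z[\frac13])$ that is Zariski
dense in $SL_2$. By strong approximation it maps onto $G:=SL_2(\F_\ell)$ for
large $\ell$, and by \cite[Theorem 1]{SV}, which extends \cite{BG}, the
resulting Cayley graphs are expanders. Put $S:=\{1,M_2,\frac13M_4^2\}$. Since
$|As\setminus A|=|As^{-1}\setminus A|$, there is $\theta>0$ independent of
$\ell$ with $|AS|\ge(1+\theta)|A|$ whenever $|A|\le|G|/2$. So $|S^r|>|G|/2$ for
some $r=O(\log\ell)$, and then $S^{2r}=G$. Now take an element of $G$ whose
upper left entry is $0$.
\pend

\begin{theorem}[Exceptional primes]
\label{main}
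There is an absolute constant $c>0$ with the following property. Let $\zeta$ be
a root of unity such that $\zeta^2$ has order $e\ge2$, and let $\ell$ be a prime
with
\[ n<\ell<\exp\big(c\sqrt{n/e}\,\big). \]
Then $d_\p$ is non-trivial for $\Ha(S_n)$ at every prime $\p$ above $\ell$. The
same holds for the Coxeter groups of types $B_n$ and $D_n$.
\end{theorem}
\proofbeg
We have $\ell>n>e(\log\ell)^2/c^2$, so $\ell>\ell_0$ if $c$ is small. By Lemmas
\ref{matrices} and \ref{expander} there are $Z$ and $J$ with
$N=2m+4=O(\log\ell)$ such that $\ell$ divides $I(Z,J)$. This number is not zero,
because $M_2$ and $M_4$ have positive entries. For small $c$ we also have
$n\ge4eN^2$. Lemmas \ref{test}, \ref{interpol} and \ref{norm} show that
$L_{\hat K}(\lambda)$ and $L_{k_\p}(\lambda)$ have different characters, with
$\lambda$ as in (\ref{lambda}).

We have $\lambda_1<eN$ and $|\lambda|<eN^2$. So there is $\lambda_0\ge\lambda_1$
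such that
\[ \nu:=(\lambda_0,\lambda_1,\dots,\lambda_N)+(e-1)N\cdot(1,\dots,1) \]
is a partition of $n$. The weight spaces of $L_\F(\nu)$ with first coordinate
$\nu_1$ form the simple module $L_\F(\lambda)$ for $\gl_N$, twisted by a power
of the determinant. So the character of $L_\F(\nu)$ depends on $\F$. By
Lemma~\ref{transfer}, with $N+1$ in place of $N$, the map $d_\p$ is non-trivial.

The algebras of types $B_n$ and $D_n$ map onto $\Ha(S_n)$: send the extra
generator to $\zeta$, respectively identify the two generators at the fork.
Triviality of $d_\p$ passes to these quotients.
\pend

\textbf{Remark 1:} Fix $e\ge2$. For all large $n$ the range in
Theorem~\ref{main} contains primes $\ell\equiv1\pmod{2e}$. For these
$\ell\nmid n!$, and we may take $K=\Q(\zeta)$ and $k_\p=\F_\ell$. So both
versions of the conjecture fail for every $e$ and all large $n$. For $e=2$ and
$e=3$ this answers the question at the end of \cite{Sp}.

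\smallskip
\textbf{Remark 2:} Let $B_e(n)$ be the largest exceptional prime for $S_n$. By
Theorems \ref{upper} and \ref{main} and Bertrand's postulate,
\[ \tfrac12\exp\big(c\sqrt{n/e}\,\big)\le B_e(n)\le\exp(2e\,n^2\,n!) \]
for all large $n$. So an explicit bound as sought in \cite{NS} exists, but no
such bound can be polynomial in $n$, for any $e$. We do not know the true order
of growth of $B_e(n)$. We have not made $c$ explicit, and our examples are far
from minimal.

\end{document}
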